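\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\newtheorem{rem}{Remark}

\begin{document}
\title{Fano manifolds without canonical degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Li and Xu proved that a one-parameter family of Fano manifolds acquires a klt Fano limit after a base change. We show that klt cannot be improved to canonical, or to $\epsilon$-lc with $\epsilon$ independent of the dimension. For every $n\ge 6$ we find a family of Fano $n$-folds and determine {\it all} of its klt Fano limits. Each has minimal log discrepancy $1/n$, and no birational modification of the family does better. We also find families of smooth hypersurfaces with a unique klt Fano limit, which is non-canonical along a prescribed Calabi--Yau manifold.
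\end{abstract}

The question behind this paper is how mild the singularities of a limit of Fano manifolds can be made. There are two parts. The first classifies the limits of certain explicit families. The second identifies the limit that is selected by the K\"ahler--Einstein metrics. We work over $\CC$.

\part{Limits of Fano Manifolds}

\section{Introduction: main results}

\subsection{Singularities of the special fiber}

By \cite[Theorem 1]{LX}, a family of Fano manifolds over a punctured curve can be completed, after a base change, by a klt Fano variety. The completion is usually not unique, so one may hope to choose it with canonical singularities. This is possible for cubic surfaces \cite{OSS} and cubic threefolds \cite{LiuXu}, where even the K\"ahler--Einstein limits are canonical. Non-canonical K\"ahler--Einstein limits occur for del Pezzo surfaces of degree two \cite{OSS}, but this does not exclude a better choice of limit.

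\begin{exmp}\label{ex}
Consider $y^2=h^2+tg$ in $\PP(1,1,1,2)$, with $h=x_0x_2-x_1^2$ and $g$ a general quartic. One limit is $(h=0,\ y^2=z^2+g)\subset\PP(1,1,1,2,2)$, which has two points of type $\frac14(1,1)$. However, rescaling $x_0$ and $x_2$ by $t^{-1/4}$ and $t^{1/4}$ gives another limit $y^2=h^2+cx_0^4$ with $c\neq0$. Its only singularity is of type $A_7$.
\end{exmp}

We show that in higher dimension there may be no such alternative. For a klt variety $Y$, let $\mld(Y)$ be the smallest log discrepancy of an exceptional divisor over $Y$. Thus $Y$ is canonical if and only if $\mld(Y)\ge1$.

\begin{defn}
Let $X$ be a Fano manifold over $\CC(t)$, and let $(C,0)\to(\mathbb A^1,0)$ be any dominant morphism from a smooth pointed curve. Let $\mY\to C$ be flat and projective, with $\mY$ normal, $K_\mY$ $\QQ$-Cartier, and special fiber $Y_0$ a klt variety.

We call $Y_0$ a {\rm klt reduction} of $X$ if the generic fiber is birational to $X_{\CC(C)}$. We call it a {\rm Fano limit} if the generic fiber is isomorphic to $X_{\CC(C)}$ and $-K_\mY$ is relatively ample.
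\end{defn}

\begin{thm}\label{main}
Let $n\ge6$, and let $h,g\in\CC[x_0,\dots,x_n]$ be general forms of degrees $n$ and $2n$. Let
\[
X=(y^2=h^2+4tg)\subset\PP(1^{n+1},n),
\]
a Fano $n$-fold over $\CC(t)$.
\begin{enumerate}
\item The Fano limits of $X$ are exactly
\[
X^\circ=(h=0,\ z_1z_2=g)\subset\PP(1^{n+1},n,n),\qquad
X^+=(hz=g)\subset\PP(1^{n+1},n).
\]
Both have $\mld=1/n$.
\item Every klt reduction of $X$ is birational to $X^\circ$ or $X^+$, and has $\mld\le1/n$.
\end{enumerate}
\end{thm}

\begin{thm}\label{hyp}
Let $p\ge3$, $m\ge\max\{p,8\}$ and $N=pm$. Let $\Gamma=(\varphi=0)\subset\PP^{p-1}$ be any smooth hypersurface of degree $p$. Take general forms $h_1,\dots,h_p$ of degree $m$ and $g$ of degree $N$ on $\PP^N$, and let
\[
X=\big(\varphi(h_1,\dots,h_p)=tg\big)\subset\PP^N .
\]
\begin{enumerate}
\item The only Fano limit of $X$ is
\[
X^\varphi=\big(h_1=\dots=h_p=0,\ \varphi(z_1,\dots,z_p)=g\big)\subset\PP(1^{N+1},m^p).
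\]
Its singular locus is $\Gamma$, and $\mld(X^\varphi)=1/m$.
\item Every klt reduction of $X$ is birational to $X^\varphi$, and has $\mld\le1/m$.
\end{enumerate}
\end{thm}

The total space of a deformation of canonical singularities is canonical \cite{Kawamata}. In particular its canonical class is $\QQ$-Cartier, and we obtain the following.

\begin{cor}
Let $X$ be as in either theorem. There is no flat projective family over any $(C,0)\to(\mathbb A^1,0)$ whose generic fiber is birational to $X_{\CC(C)}$ and whose special fiber is a variety with canonical singularities.
\end{cor}

\begin{rem}
These are sharpness results for the theorem of Li and Xu, and they are narrower in scope than that theorem. We do not decide whether canonical limits always exist in dimensions $3$, $4$ and $5$, or whether $1/n$ is the worst value in dimension $n$.

Limits of the shape $X^\circ$ appear in \cite{OSS} for surfaces, and similar ones appear in \cite{ACKLP} for quartic threefolds. The new point here is the exclusion of every other limit.
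\end{rem}

\subsection{Outline of the proof}

A Fano limit is detected by a single pluri-anticanonical divisor $D$ on the generic fiber. The idea is to find, for every $D$, an explicit model on which $D$ has log canonical reduction.

\medskip\noindent{\bf Step 1.}
We construct a segment of models for Theorem \ref{main}, with special fiber $X^+$ at the ends and $X^\circ$ in the interior. For Theorem \ref{hyp} we construct a single model. On the segment, the equation of $D$ defines a concave function, and we choose a point where it is maximal (Section \ref{s-models}).

\medskip\noindent{\bf Step 2.}
We prove that the reduction of $D$ on the chosen model is log canonical. The input is that the Fano manifold $(h=0)$, respectively $(h_1=\dots=h_p=0)$, has global log canonical threshold one. This fails for the conic in Example \ref{ex} (Section \ref{s-lc}).

\medskip\noindent{\bf Step 3.}
A comparison of discrepancies identifies any Fano limit with one of our models. The MMP and birational superrigidity then reduce an arbitrary klt reduction to a Fano limit (Section \ref{s-proof}).

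\section{Birational preliminaries}

\subsection{Notation and conventions}

Our terminology is that of \cite{KM}. Families over $C$ are considered near $0$. We put $K=\CC(C)$ and let $\pi$ be a local parameter at $0$. Base change does not alter the special fiber of a Fano limit, so we make further base changes freely. We use inversion of adjunction in both the plt form \cite[5.50]{KM} and the lc form \cite{Kawakita}.

For a nonzero rational top form $\omega$ and a divisorial valuation $u=c\cdot\ord_E$, put $A_\omega(u)=c(1+\ord_E\omega)$. For the trivial valuation put $A_\omega=0$. We have $A_{f\omega}(u)=A_\omega(u)+u(f)$. By the Hurwitz formula, $A_\omega(u)$ is unchanged when $u$ is extended to a finite field extension.

Suppose that $Y$ is polarized by $\mathcal O(1)$ and that $\Div\omega=-\Div x_0$ for a linear form $x_0$. For $0\ne s\in H^0(\mathcal O(k))$, the log discrepancy of $(Y,\frac1k\Div s)$ at $u$ is
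\begin{equation}\label{ld}
A_\omega(u)-\tfrac1k\,u(s/x_0^k).
\end{equation}

\begin{lem}\label{forms}
Let $\omega$ be a top form of a function field $L$, and let $\xi$ be transcendental over $L$. Let $u$ be a divisorial valuation of $L(\xi)$, and put $v=u|_L$. Then $A_{\omega\wedge d\xi/\xi}(u)\ge A_\omega(v)$.
\end{lem}
\begin{proof}
The valuation $v$ is divisorial or trivial. We can write $\omega=f\bigwedge_i dy_i/y_i$ with $v(f)=A_\omega(v)$. Indeed, in the divisorial case take for the $y_i$ a uniformizer and lifts of a transcendence basis of the residue field. In the trivial case take any transcendence basis. The lemma follows because a wedge of logarithmic differentials has at most a simple pole along every divisor.
\end{proof}

\subsection{Results used}

\begin{thm}[Pukhlikov]\label{alpha}
Let $V$ be one of the following.
\begin{enumerate}
\item A general hypersurface of degree $n\ge6$ in $\PP^n$ {\rm\cite{P05}}.
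\item A general Fano complete intersection of index one, codimension $p$ and dimension at least $2p+3$, whose largest degree is at least $8$ {\rm\cite{P18}}.
\end{enumerate}
Then $(V,B)$ is log canonical for every effective $B\sim_\QQ-K_V$.
\end{thm}

\begin{thm}[\cite{P89}, \cite{dF}]\label{rigid}
Let $X$ be a smooth double cover of $\PP^n$ branched in degree $2n$, or a smooth hypersurface of degree $n+1$ in $\PP^{n+1}$, over a field $K$ of characteristic zero. Assume $n\ge4$. Then every terminal Mori fiber space over $K$ that is birational to $X$ is isomorphic to $X\to{\rm Spec}\,K$.
\end{thm}

The cited papers show that $(X,\frac1k\mathcal M)$ is canonical over $\bar K$ for every mobile system $\mathcal M\subset|-kK_X|$. The statement over $K$ follows by the Noether--Fano inequality.

\subsection{Comparison of models}

The next lemma is a version of a known argument; see \cite{Corti}, \cite{Cheltsov} and \cite{BX}.

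\begin{lem}\label{compare}
Let $\mX,\mY\to C$ be families defining Fano limits $X_0,Y_0$ of $X$. Let $B\sim_\QQ-K_X$ be an effective divisor on $X_K$, with closures $B_\mX$ and $B_\mY$. If $(X_0,B_\mX|_{X_0})$ is lc and $(Y_0,B_\mY|_{Y_0})$ is klt, then $\mX\cong\mY$.
\end{lem}
\begin{proof}
Let $A$ and $A'$ denote the log discrepancies of $(\mX,X_0+B_\mX)$ and $(\mY,Y_0+B_\mY)$. By inversion of adjunction, $A\ge0$, and $A'(E)>0$ for every divisor $E\neq Y_0$.

Since the special fibers are integral, both log canonical classes are $\QQ$-linearly trivial over $C$. On a common resolution their pullbacks differ by a numerically trivial divisor supported on the special fiber. By Zariski's lemma it is a multiple of that fiber. Hence there is a constant $c$ with
\[
A'(E)=A(E)+c\ord_E(\pi)\qquad\text{for all }E.
\]
Taking $E=Y_0$ gives $c\le0$. Taking $E=X_0$ gives $A'(X_0)=c\le0$, so $X_0$ and $Y_0$ are the same divisor. Thus $\mX\dashrightarrow\mY$ is an isomorphism in codimension one. Both anticanonical classes are relatively ample, so it is an isomorphism.
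\end{proof}

\section{Construction of the models}\label{s-models}

Put $V=(h=0)$ in Theorem \ref{main} and $V=(h_1=\dots=h_p=0)$ in Theorem \ref{hyp}. In both cases $V$ is smooth, $-K_V=\mathcal O(1)$, and $G=V\cap(g=0)$ is a smooth divisor. Theorem \ref{alpha} applies to $V$. So for every divisorial valuation $v$ on $V$ and every form $b$ not vanishing identically on $V$,
\begin{equation}\label{base}
v(\Div b)\le\deg(b)\,A_V(v),\qquad v(G)\le A_V(v).
\end{equation}
The generic fibers $X$ are smooth because $(g=0)$ is smooth.

\subsection{Singularities}

\begin{lem}\label{sing}
The varieties $X^\circ$, $X^+$ and $X^\varphi$ are klt Fano varieties with $-K=\mathcal O(1)$. Their minimal log discrepancies are $1/n$, $1/n$ and $1/m$. The singular locus of $X^\varphi$ is $\Gamma$.
\end{lem}
\begin{proof}
The smoothness of $V$, $G$ and $\Gamma$ shows that all three are smooth where $x\ne0$. We examine the locus $x=0$.

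On $X^\circ$ it consists of two points, each with chart $(h=0)/\mu_n$. On $X^+$ it is one point, with chart $(h=g)/\mu_n$. Here $\mu_n$ acts by scalars on $\mathbb A^{n+1}$. In both charts, blowing up the origin before taking the quotient gives a resolution with exceptional divisor $V$, of log discrepancy $1$. The group $\mu_n$ acts on the blow-up by reflections along $V$ and freely elsewhere. So the quotient is smooth, and its exceptional divisor has log discrepancy $1/n$.

On $X^\varphi$ the locus is $\Gamma$. In a chart $z_i=1$, we can solve the $\mu_m$-invariant equation $\varphi(z)=g(x)$ for one of the other $z_j$. So along $\Gamma$ the variety is analytically a product of $\mathbb A^{p-2}$ and $(h_1=\dots=h_p=0)/\mu_m$. The same blow-up gives log discrepancy $1/m$.

The formula for $K$ follows by adjunction.
\end{proof}

\subsection{The model for Theorem \ref{hyp}}

After a base change, assume $t=\pi^{pe}$. The equations
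\[
h_i=\pi^ez_i\quad(1\le i\le p),\qquad\varphi(z)=g
\]
define a flat family $\mX^\varphi$ with generic fiber $X_K$ and special fiber $X^\varphi$. Its anticanonical class is $\mathcal O(1)$, so $X^\varphi$ is a Fano limit.

\subsection{The models for Theorem \ref{main}}

Put $Z_1=(y+h)/2$ and $Z_2=(y-h)/2$. Then $X$ is given by $Z_1-Z_2=h$ and $Z_1Z_2=tg$. Assume $t=\pi^e$. For an integer $0\le a\le e$, substitute $Z_1=\pi^az_1$ and $Z_2=\pi^{e-a}z_2$ to obtain the flat family
\[
\mX^a=\big(\pi^az_1-\pi^{e-a}z_2=h,\ \ z_1z_2=g\big).
\]
Its special fiber is $X^\circ$ for $0<a<e$. For $a=0$ it is $X^+$, with $z_1=h$ and $z_2=z$. The involution $(Z_1,Z_2)\mapsto(-Z_2,-Z_1)$ exchanges $\mX^a$ and $\mX^{e-a}$. Thus $X^\circ$ and $X^+$ are Fano limits.

Fix a graded complement $W$ of the ideal $(h)$ in $\CC[x]$. Write $z^{[j]}=z_1^j$ for $j\ge0$ and $z^{[j]}=z_2^{-j}$ for $j<0$, and define $Z^{[j]}$ in the same way. The homogeneous coordinate ring of each special fiber is
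\begin{equation}\label{basis}
\bigoplus_{j\in\mathbb Z}W\,z^{[j]}.
\end{equation}
This is clear for $X^\circ$. For $X^+$ these spaces span, because $\CC[x]=\bigoplus_{j\geq0} Wh^j$ and the relation $hz=g$ lowers the degree in $z$. The sum is direct because $X^+$ and $X^\circ$ have the same Hilbert series. By Nakayama's lemma, the same expressions give a basis of the coordinate ring of $\mX^a$ over $\mathcal O_{C,0}$.

We call the integers $j$ with $b_j\ne0$ the {\it indices} of $\sum b_jz^{[j]}$.

\begin{prop}\label{choose}
Let $0\ne s\in H^0(X_K,\mathcal O(k))$. After a base change and possibly the involution, there is an integer $0\le a<e$ such that the closure of $\Div s$ in $\mX^a$ restricts to $\Div\bar s$ on the special fiber, where
\begin{enumerate}
\item $\bar s$ has an index $\le0$;
\item if $a>0$, then $\bar s$ also has an index $\ge0$.
\end{enumerate}
\end{prop}
\begin{proof}
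Write $s=\sum b_jZ^{[j]}$ with $b_j\in W\otimes K$. By \eqref{basis}, the order of $s$ along the special fiber of $\mX^a$ is
\[
\nu(a)=\min_j\big(\ord_\pi b_j+e\max\{-j,0\}+ja\big).
\]
The indices of the reduction $\bar s$ of $\pi^{-\nu(a)}s$ are the $j$ attaining this minimum.

Choose a rational $a\in[0,e]$ at which $\nu$ is maximal, and make it integral by a base change. Using the involution we may assume $a<e$. If all indices were positive, $\nu$ would increase to the right of $a$. If $a>0$ and all were negative, $\nu$ would increase to the left.
\end{proof}

\section{Log canonicity of the reduction}\label{s-lc}

In this section $s$ is a nonzero section of $\mathcal O(k)$ on a special fiber. Given a linear form $x_0$, we let $\omega_V$ be a top form on $V$ with divisor $-\Div x_0$.

\subsection{The interior of the segment}

\begin{prop}\label{interior}
If $s$ has an index $\le0$ and an index $\ge0$, then $(X^\circ,\frac1k\Div s)$ is lc.
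\end{prop}
\begin{proof}
Let $u$ be a divisorial valuation on $X^\circ$, and let $v$ be its restriction to $\CC(V)$. Choose $x_0$ so that $(x_0=0)$ does not contain the center of $v$. Put $A=A_V(v)=A_{\omega_V}(v)$ and $\zeta=z_1/x_0^n$.

Then $\CC(X^\circ)=\CC(V)(\zeta)$, and $\omega=\omega_V\wedge d\zeta/\zeta$ has divisor $-\Div x_0$. Lemma \ref{forms} gives
\[
\rho:=A_\omega(u)-A\ge0.
\]

Write $s=\sum b_jz^{[j]}$. Substituting $z_2=g/z_1$ gives $F:=s/x_0^k=\sum c_j\zeta^j$, where $c_j$ is the dehomogenization of $b_jg^{\max\{-j,0\}}$. For each index $j$ we have $\deg b_j=k-n|j|$, so \eqref{base} gives
\[
v(c_j)\le(k-n|j|)A+|j|A\le kA.
\]
Put $\lambda=u(\zeta)$. By assumption some index satisfies $j\lambda\le0$. Hence
\[
\mu:=\min_j\big(v(c_j)+j\lambda\big)\le kA.
\]

Extend $\CC(V)$ finitely, and extend $u$ and $v$ accordingly, so that $F=c\,\zeta^{j_0}\prod_{i=1}^l(\zeta-\alpha_i)$ with $\alpha_i\ne0$. Here $l\le2k/n$. By Gauss's lemma,
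\[
\mu=v(c)+j_0\lambda+\sum_i\min\{\lambda,v(\alpha_i)\}.
\]
We claim that $u(\zeta-\alpha_i)\le\min\{\lambda,v(\alpha_i)\}+\rho$. This is clear if $v(\alpha_i)\ne\lambda$. Otherwise apply Lemma \ref{forms} to
\[
\omega_V\wedge\frac{d(\zeta-\alpha_i)}{\zeta-\alpha_i}=\frac{\zeta}{\zeta-\alpha_i}\,\omega.
\]
It gives $A_\omega(u)+\lambda-u(\zeta-\alpha_i)\ge A$, which is the claim.

Summing over $i$, we find
\[
u(F)\le\mu+l\rho\le k(A+\rho)=kA_\omega(u).
\]
Thus \eqref{ld} is nonnegative.
\end{proof}

\subsection{The ends of the segment}

\begin{prop}\label{ends}
If $s$ has an index $\le0$, then $(X^+,\frac1k\Div s)$ is lc.
\end{prop}
\begin{proof}
Let $-J$ be the smallest index, so that $0\le J\le k/n$. The projection $X^+\dashrightarrow\PP^n$ is birational, with $z=g/h$. Hence $s=\Phi/h^J$, where
\[
\deg\Phi=k+nJ\le2k,\qquad\Phi\equiv b_{-J}\,g^J\pmod h.
\]
The form $dx_1\wedge\dots\wedge dx_n/h$ in the chart $x_0=1$ has divisor $-\Div x_0$ on $X^+$. By \eqref{ld}, our pair therefore has the same log discrepancies as
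\[
\big(\PP^n,\ (1-\tfrac Jk)V+B\big),\qquad B=\tfrac1k\Div\Phi.
\]

By \eqref{base}, the pair $(V,B|_V)=\big(V,\frac1k(\Div b_{-J}+JG)\big)$ is lc. So $(\PP^n,V+B)$ is lc near $V$. It remains to show that the non-lc locus $\Sigma$ of $(\PP^n,B)$ is empty.

The set $\Sigma$ is closed and misses the ample divisor $V$, so it is finite. Choose a hyperplane $H$ missing $\Sigma$. For small $\epsilon>0$, the non-klt locus of $(\PP^n,H+(1-\epsilon)B)$ is $H\sqcup\Sigma$. The boundary has degree less than $3\le n+1$, so this locus is connected by the Koll\'ar--Shokurov theorem \cite[17.4]{Ko92}. Hence $\Sigma=\emptyset$.
\end{proof}

\subsection{The hypersurface case}

After a finite cover, $X^\varphi$ is birational to a product. We can then follow the usual argument for thresholds on products \cite{P05, CS}.

\begin{prop}\label{fibration}
The pair $(X^\varphi,\frac1k\Div s)$ is lc for every $s\neq0$.
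\end{prop}
\begin{proof}
Let $S=(\varphi(\zeta)=1)\subset\mathbb A^p$. Its closure $\bar S\subset\PP^p$ is smooth, with hyperplane section $\Gamma$ at infinity. The residue form $\omega_S=d\zeta_1\cdots d\zeta_p/d\varphi$ has divisor $-\Gamma$.

We first show that
\begin{equation}\label{fiber}
\big(\bar S,\ \Gamma+\tfrac1k\Div F_0\big)\ \text{ is lc}
\end{equation}
for every nonzero polynomial function $F_0$ on $S$ of degree at most $k/m$. Since $p\ge3$, the divisor $\Gamma$ is irreducible. So $\Div F_0=D-j\Gamma$, where $0\le j\le k/m$ and $D\in|\mathcal O(j)|$ does not contain $\Gamma$. Both $D$ and $D|_\Gamma$ have degree $jp\le k$, hence multiplicity at most $k$ at every point. Thus $(\bar S,\frac1kD)$ and $(\Gamma,\frac1kD|_\Gamma)$ are lc. Inversion of adjunction now gives \eqref{fiber}.

Choose $u$, $v$, $x_0$ and $A$ as in Proposition \ref{interior}. Adjoin $\gamma=(g/x_0^N)^{1/p}$, extend the valuations, and put $\zeta_i=z_i/(x_0^m\gamma)$. This identifies $\CC(X^\varphi)(\gamma)$ with the function field of $V'\times\bar S$, where $\CC(V')=\CC(V)(\gamma)$. Since $\deg\varphi=p$, the residue form is invariant under scaling. So a form with divisor $-\Div x_0$ on $X^\varphi$ becomes $\omega=\omega_V\wedge\omega_S$.

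Choose monomials $z^I$ forming a basis of $\CC[z]/(\varphi)$. They also form a basis of the coordinate ring of $X^\varphi$ over that of $V$, and the $\zeta^I$ are linearly independent on $S$. Write $s=\sum b_Iz^I$. Then
\[
s/x_0^k=\sum c_I\zeta^I,\qquad c_I=\gamma^{|I|}\,b_I/x_0^{k-m|I|}.
\]
By \eqref{base}, every nonzero $c_I$ satisfies $v(c_I)\le(k-m|I|+|I|/p)A\le kA$. Let $c$ be a coefficient of smallest value, and put $F=s/(c\,x_0^k)$.

Suppose that $v$ is a multiple of $\ord_E$. Take for $V'$ a small smooth neighborhood of the generic point of $E$, on which $E$ is smooth, all $c_I/c$ are regular, and $\Div\omega_V$ is supported on $E$. The valuation $u$ has a center on $V'\times\bar S$. The divisor
\[
\Delta=V'\times\Gamma+\tfrac1k\Div F
\]
is effective. Since one coefficient of $F$ equals $1$, it restricts to a boundary as in \eqref{fiber} on every fiber over $V'$. By inversion of adjunction, $(V'\times\bar S,\ E\times\bar S+\Delta)$ is lc. Evaluating its log discrepancy at $u$ gives
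\[
A_\omega(u)-A-\tfrac1ku(F)\ge0.
\]
If $v$ is trivial, the same argument applies with $E$ omitted. As $v(c)\le kA$, we conclude that \eqref{ld} is nonnegative.
\end{proof}

\section{Proof of theorems}\label{s-proof}

\begin{proof}[Proof of part (1) of Theorems \ref{main} and \ref{hyp}]
Section \ref{s-models} shows that the listed varieties are Fano limits with the stated singularities.

Let $\mY\to C$ define any Fano limit. For $k$ large and divisible, a general member $D_0\in|-kK_{Y_0}|$ makes $(Y_0,\frac1kD_0)$ klt, and it lifts to $\mY$ by Serre vanishing. On the generic fiber the lift is $\Div s$ for some $s\in H^0(X_K,\mathcal O(k))$.

In Theorem \ref{main}, take the model $\mX^a$ given by Proposition \ref{choose}. The reduction of $\frac1k\Div s$ on it is lc, by Proposition \ref{interior} if $a>0$ and by Proposition \ref{ends} if $a=0$. In Theorem \ref{hyp}, the reduction on $\mX^\varphi$ is lc by Proposition \ref{fibration}. In each case Lemma \ref{compare} identifies the base change of $\mY$ with this model.
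\end{proof}

\begin{proof}[Proof of part (2) of Theorems \ref{main} and \ref{hyp}]
Let $\mY\to C$ define a klt reduction. Then $(\mY,Y_0)$ is plt. Since $Y_0$ is Cartier, every exceptional divisor centered in $Y_0$ has positive discrepancy with respect to $\mY$. So a $\QQ$-factorial terminalization $f:\mY_1\to\mY$ \cite[1.4.3]{BCHM} extracts only horizontal divisors. Its special fiber $Y_1$ is integral, and
\[
f^*(K_\mY+Y_0)=K_{\mY_1}+Y_1+B,\qquad B\ge0.
\]

The generic fiber is uniruled. Hence a $K_{\mY_1}$-MMP over $C$ with scaling,
\[
\mY_1\dashrightarrow\mY_2\dashrightarrow\cdots\dashrightarrow\mY_l,
\]
ends with a Mori fiber space \cite[1.3.3]{BCHM}. The special fibers $Y_i$ are numerically trivial over $C$. So they are never contracted, and each $(\mY_i,Y_i)$ is plt. By Theorem \ref{rigid}, the generic fiber of $\mY_l$ is $X_K$ and the base of the Mori fiber space is $C$. Thus $Y_l$ is a Fano limit, and it is birational to $Y_0$.

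On a common resolution, the pullback of $K_\mY+Y_0$ minus the pullback of $K_{\mY_l}+Y_l$ is effective, by $B\ge0$ and the negativity lemma. Its support does not contain the strict transform of $Y_0$. Restricting to this strict transform gives
\[
A_{Y_0}(E)\le A_{Y_l}(E)\qquad\text{for every divisor $E$ over $Y_0$}.
\]
By part (1), some $E$ has $A_{Y_l}(E)=1/n$, respectively $1/m$. Then $A_{Y_0}(E)<1$, so $E$ is exceptional over $Y_0$, and the bound on $\mld(Y_0)$ follows.
\end{proof}

\part{Application to K\"ahler--Einstein Limits}

\section{K-stability of the limits}

The smooth members of our families are K-stable \cite{Dervan, Fujita}, so they carry K\"ahler--Einstein metrics. If such a family has a K-polystable Fano limit, the metrics converge to its weak K\"ahler--Einstein metric in the Gromov--Hausdorff sense \cite{LWX, SSY}.

\begin{cor}
The variety $X^\circ$ is K-polystable, and $X^\varphi$ is K-stable. They are therefore the Gromov--Hausdorff limits, as $t\to0$, of the K\"ahler--Einstein manifolds in Theorems \ref{main} and \ref{hyp}.
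\end{cor}
\begin{proof}
For a divisor $E$ over a klt Fano variety, let $T(E)$ and $S(E)$ be the maximal and expected vanishing orders of $-K$ along $E$. We always have $S(E)<T(E)$.

On $X^\varphi$, Proposition \ref{fibration} gives $T(E)\le A(E)$. So $A(E)>S(E)$ for all $E$, which implies K-stability by the Fujita--Li valuative criterion (see \cite{BX}).

On $X^\circ$ the group $\mathbb G_m\rtimes\mathbb Z/2$ acts. The torus has weights $1$ and $-1$ on $z_1$ and $z_2$, and the involution $\sigma$ exchanges them. By \cite[Corollary 4.14]{Zhuang}, a klt Fano variety is K-polystable if $A(E)>S(E)$ for all divisors $E$ invariant under a reductive group.

Let $E$ be invariant. Its filtration is torus invariant, so $T(E)$ is computed by sections of the form $s=bz^{[j]}$. For such a section of degree $k$, the product $s\cdot\sigma(s)=b^2g^{|j|}$ has the single index $0$. Proposition \ref{interior} gives $2\ord_E(s)\le2kA(E)$. Hence $S(E)<T(E)\le A(E)$.
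\end{proof}

\end{document}
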